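\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vt}{\vartheta}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\hf}{\frac12}

\begin{document}
\title{Stability of de Sitter Space and Sharp Regularity at the Conformal Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact Sobolev regularity of the scattering data of asymptotically de Sitter vacuum spacetimes in all dimensions $n+1\geq4$. For every real $k>\frac n2+1$, Cauchy data in $H^k\times H^{k-1}$ correspond to Fefferman--Graham data in $H^{k+\frac{n-1}2}\times H^{k-\frac{n+1}2}$, with a logarithmic renormalization if $n$ is even. In a fixed wave gauge this correspondence is a homeomorphism. It holds on every closed spatial manifold and needs no smallness at the conformal boundary. The scattering data determine the spacetime near the boundary up to isometry. Near de Sitter space we obtain a global scattering map which loses no derivatives and is a homeomorphism.
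\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Einstein vacuum equation with positive cosmological constant, normalized as
\begin{equation}\label{eq:E}
\Ric g=ng,
\end{equation}
for Lorentzian metrics in $n+1\geq4$ dimensions. The model solution is de Sitter space, $g_{\mathrm{dS}}=-\dd t^2+\cosh^2(t)\,g_{\mathbb S^n}$. In the variable $s=2e^{-t}$ it has the form $g=s^{-2}(-\dd s^2+H)$ with
\begin{equation}\label{eq:FG}
H=g_{(0)}+s^2g_{(2)}+\dots+s^n\big(\log(s)\,\mathcal O+g_{(n)}+c\,g_{(0)}\big)+\dots
\end{equation}
The future conformal boundary $\I^+$ is $\{s=0\}$. Fefferman and Graham \cite{FG} showed that a formal solution of this form is determined by its \emph{scattering data}. These are the metric $g_{(0)}$ and the trace-free tensor $g_{(n)}$, whose divergence is prescribed by $g_{(0)}$. The obstruction tensor $\mathcal O$ and the function $c$ are computed from $g_{(0)}$ and vanish for odd $n$.

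We ask which scattering data come from Cauchy data $(\gamma,K)\in H^k\times H^{k-1}$. The answer is those with
\begin{equation}\label{eq:norm}
\big(g_{(0)},\ g_{(n)}-(\log\Lambda)\mathcal O\big)\in H^{k+\frac{n-1}2}\times H^{k-\frac{n+1}2},\qquad\Lambda=(1+\nabla^*\nabla)^{1/2}.
\end{equation}
In particular the boundary metric is $\frac{n-1}2$ derivatives smoother than the initial metric.

\subsection{Stability}
For $n=3$, Friedrich \cite{Fr1,Fr2} proved the stability of de Sitter space and the correspondence with scattering data. Anderson \cite{An} treated odd $n$, with data $(g_{(0)},g_{(n)})\in H^{r+n}\times H^r$, $r>\frac n2+2$. Kami\'nski \cite{Ka} found a gap in the hyperbolicity argument there and closed it for smooth data. Ringstr\"om \cite{Ri1} proved stability for all $n$ without extracting scattering data. Leimbacher \cite{Le}, adapting \cite{HV}, obtained the expansion \eqref{eq:FG} for all $n$, for smooth data that are small in a Sobolev norm of high order.

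The sharpest earlier result is due to Cicortas \cite{Ci2,Ci3}. For even $n$ and smooth data that are small in a norm of sufficiently high order, he bounds the scattering data at $\I^+$ by those at $\I^-$ without loss of derivatives. The renormalization in \eqref{eq:norm} is his \cite{Ci1,Ci2}. Our first result, stated precisely in Theorem~\ref{thm:dS}, is the following.

\begin{theorem}[Stability of de Sitter space, rough version]\label{thm:rough1}
Let $n\geq3$ and $k>\frac n2+1$. Vacuum data at a small distance $\epsilon$ in $H^k\times H^{k-1}$ from those of a round slice of de Sitter space have a causally geodesically complete development. Its scattering data at $\I^\pm$ are at distance $O(\epsilon)$ from $(g_{\mathbb S^n},0)$ in the space \eqref{eq:norm}. Conversely, scattering data at a small distance $\epsilon$ in this space, given at either end, belong to a global solution. Its Cauchy data, and its scattering data at the other end, are at distance $O(\epsilon)$ from the de Sitter ones. All these maps are continuous.
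\end{theorem}

\subsection{Asymptotic expansion}
Theorem~\ref{thm:rough1} follows from a statement near $\I^+$ that involves no smallness. We use the gauge in which $\Box_gs=(n-1)s$ and the projection to the spatial manifold is a wave map. This gauge leaves $n+1$ functions free. On a Cauchy surface they are the lapse and shift, and at $\I^+$ they are two expansion coefficients that we call \emph{gauge data}. The precise version of the next result is Theorem~\ref{thm:main}.

\begin{theorem}[Main result, rough version]
Let $X$ be a closed manifold of dimension $n\geq3$ and let $k>\frac n2+1$. Consider vacuum metrics on $(0,s_0]\times X$ in the above gauge which have Cauchy data in $H^k\times H^{k-1}$ and are asymptotically de Sitter in a weak pointwise sense.
\begin{enumerate}
\item Each of them has the expansion \eqref{eq:FG} through order $n$, and its scattering data satisfy \eqref{eq:norm}.
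\item All scattering data satisfying \eqref{eq:norm} occur for some $s_0$. They determine the metric near $\I^+$ up to isometry.
\item The map from Cauchy data, lapse and shift to scattering data and gauge data is a homeomorphism between open sets.
\end{enumerate}
\end{theorem}

Since this is an equivalence for every $k$, the exponents cannot be improved in either direction. For smooth scattering data, existence is due to Rodnianski and Shlapentokh-Rothman \cite{RS}; see also Hintz \cite{Hi}. Here $g_{(n)}$ needs only slightly more than half a derivative, in every dimension. Compared with \cite{Ci2}, we treat both parities of $n$, rough data and large data on any $X$. We also prove continuity at every point and identify the matching regularity of the Cauchy data. The expansion theorem of \cite{Le} is recovered in Remark~\ref{re:smooth}.

\begin{remark}
The bound $k>\frac n2+1$ is the threshold of the classical local theory. Local existence is known somewhat below it \cite{ST}, and we prove nothing in that range. Also, our gauge selects coordinates on $\I^+$ and a representative of the conformal class, not the same ones as in \cite{Ci2}. We do not pass to the quotient by these choices.
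\end{remark}

\subsection{Method of proof and outline}
On de Sitter space, a linear wave of frequency $\lambda$ is a function of $z=s\lambda$. It behaves like $c_0+\dots+c_nz^n$ for $z\ll1$ and oscillates with amplitude $z^{(n-1)/2}$ for $z\gg1$. This explains the exponents; see \cite{Va,Ba,Ci1} for the linear theory. The purpose of our gauge is that every component of the metric, and of the gauge error, has this same amplitude at high frequency, while all indicial roots lie in $[0,n]$. Sharp estimates then hold in both directions of time.

Several ideas are borrowed. The use of indicial roots follows \cite{Va,HV,Le}. The regimes $z\leq1$ and $z\geq1$ are treated separately as in \cite{Ci1,Ci3}. Solutions are built from the boundary by the limiting procedure of \cite{Hi}. Continuity is obtained from frequency envelopes \cite{Ta,IT}. Eigenfunctions were used to compactify Riemannian Einstein metrics in \cite{Lee}.

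Section~\ref{se:an} introduces the function spaces, including an algebra of expansions with rough coefficients. Section~\ref{se:st} contains the gauge, the energy estimates and stability. Section~\ref{se:ex} treats the conformal boundary and proves the main results.

\section{Analysis}\label{se:an}
\subsection{Domain}
Throughout, $n\geq3$, $k>\frac n2+1$, and
\[
p=\tfrac{n-1}2,\qquad a=k+p>n+\tfrac12,\qquad\ell=n+\tfrac54 .
\]
Let $(X,\sigma)$ be a smooth closed Riemannian $n$-manifold with connection $\nabla$. We work on $(0,s_0]\times X$ with $s_0\leq1$, and $-\partial_s$ points to the future. With $\nabla_0=\partial_s$, the symbols $\nabla_\alpha$ denote the connection of $-\dd s^2+\sigma$. We put
\[
\vt=s\partial_s,\qquad Df=(\vt f,\ s\nabla f,\ sf).
\]
The letters $F,G$ denote smooth bundle maps, which may also depend smoothly on $(s,x)\in[0,1]\times X$. The map $G$ changes from line to line. Arguments in square brackets enter multilinearly.

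\subsection{Weighted spaces}
For dyadic $\lambda\geq1$, let $\|f\|_\lambda$ be the $L^2$ norm of the spectral projection of $f$ to $\lambda\leq\Lambda<2\lambda$. We may equally use the Euclidean Littlewood--Paley pieces $P_\lambda$ of $f$, localized in charts. Indeed, cutoffs and coordinate changes preserve all Sobolev spaces, so each of the two sequences of norms is bounded by the convolution of the other with $C_N\min(\lambda/\lambda',\lambda'/\lambda)^N$, for every $N$.

Fix $a_0\in(n+\hf,a)$. A \emph{profile} is a sequence $\rho_\lambda$ with $1\leq\rho_1\leq2$ and $2^{-a-1}\leq\rho_{2\lambda}/\rho_\lambda\leq2^{-a_0}$. It is \emph{summable} if $\lambda^a\rho_\lambda$ is square summable. Constants never depend on the profile. If $\sum c_\lambda^2\leq1$, then
\begin{equation}\label{eq:env}
\lambda^a\rho_\lambda=\lambda^{-\epsilon}+\sup_{\lambda'}\min(\lambda/\lambda',\lambda'/\lambda)^\epsilon|c_{\lambda'}|,\qquad\epsilon=\min(1,a-a_0),
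\end{equation}
defines a profile with $|c_\lambda|\leq\lambda^a\rho_\lambda$ and $\sum(\lambda^a\rho_\lambda)^2\leq C$. Hence estimates that hold for all profiles imply estimates in Sobolev spaces.

Given a profile, define at each time $s$
\[
|f|_{\mu,\nu}=\sup_\lambda\frac{\|f(s)\|_\lambda}{\rho_\lambda\,m_{\mu,\nu}(s\lambda)},\qquad m_{\mu,\nu}(z)=z^\mu(1+z)^{\nu-\mu},
\]
and let $\X^{\mu,\nu}$ be the space with norm $\sup_s|f|_{\mu,\nu}$. The index $\mu$ governs the region $s\lambda\leq1$ and $\nu$ governs $s\lambda\geq1$. The spaces decrease in $\mu$, increase in $\nu$, and satisfy $\X^{\mu,\nu}\cap\X^{\mu',\nu'}\subset\X^{\mu,\nu'}$. Both $s\nabla$ and multiplication by $s$ map $\X^{\mu,\nu}$ to $\X^{\mu+1,\nu+1}$. For $0\leq\theta\leq\hf$ we have $m_{\theta,p+1}(s\lambda)\lesssim s^\theta\lambda^{p+1}$. Since $\frac n2+p+1=n+\hf<a_0$, it follows that
\begin{equation}\label{eq:sob}
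\begin{gathered}
\|f\|_{L^\infty}\lesssim\sum_\lambda\lambda^{n/2}\|f\|_\lambda\lesssim s^\theta|f|_{\theta,p+1},\\
\|f\|_{L^2}\lesssim s^{n+\hf}|f|_{n+\hf,n+\hf}.
\end{gathered}
\end{equation}

\begin{lemma}[Products and commutators]\label{le:prod}
\leavevmode
\begin{enumerate}
\item For $0\leq\mu,\nu\leq p+1$,
\[
|fh|_{\mu,\nu}\lesssim\|f\|_{L^\infty}|h|_{\mu,\nu}+\|h\|_{L^\infty}|f|_{\mu,\nu},\qquad|F(f)|_{0,\nu}\leq C(1+|f|_{0,\nu}),
\]
where $C$ depends on a compact set containing the range of $f$.
\item Let $\mu_i\geq0$, $0\leq\nu_i\leq\nu$, $\mu_1+\mu_2\leq2n+1$ and $\nu_1+\nu_2\leq\min(2n+1,\nu+p+1)$. For $0\leq\theta\leq\min(\mu_1,\mu_2,\hf)$,
\[
|fh|_{\mu_1+\mu_2-\theta,\nu}\lesssim s^\theta|f|_{\mu_1,\nu_1}|h|_{\mu_2,\nu_2}.
\]
\item Let $A,Y$ be compactly supported in a chart, and let $0\leq\mu\leq n+2$, $p\leq\nu\leq p+2$. Then $\rho_\lambda^{-1}\|[P_\lambda,A]s\partial_iY\|_{L^2}$ is bounded by a constant times each of
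\begin{gather*}
m_{\hf,p+1}(s\lambda)\big(\|s\partial_xA\|_{L^\infty}|Y|_{\hf,p+1}+\|Y\|_{L^\infty}|A|_{0,p}\big),\\
s^{1/2}m_{\mu,\nu}(s\lambda)\,|A|_{0,p}|Y|_{\mu,\nu}.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
We work in charts and use that $\rho_\lambda m_{\mu,\nu}(s\lambda)$ decreases geometrically in $\lambda$, uniformly in $s$, if $\mu,\nu<a_0$. Part (1) then follows from the standard bounds \cite[Chapter~2]{BCD}
\begin{align*}
\|fh\|_\lambda&\lesssim\sum_{\lambda'\gtrsim\lambda}\big(\|f\|_{L^\infty}\|h\|_{\lambda'}+\|h\|_{L^\infty}\|f\|_{\lambda'}\big),\\
\|F(f)\|_\lambda&\lesssim\lambda^{-N}+\sum_{\lambda'}\min(1,\lambda'/\lambda)^N\|f\|_{\lambda'}.
\end{align*}

(2) Normalize both norms to $1$. Suppose $f$ has frequency $\lambda'\lesssim\lambda$ and $h$ has frequency $\sim\lambda$. Factor $m_{\mu_1,\nu_1}=m_{\theta,\nu_1+\nu_2-\nu}\,m_{\mu_1-\theta,\nu-\nu_2}$. The first factor is at most $m_{\theta,p+1}$ and the second is nondecreasing. By Bernstein's inequality and \eqref{eq:sob}, these terms contribute at most
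\[
\sum_{\lambda'\lesssim\lambda}\lambda'^{n/2}\rho_{\lambda'}m_{\theta,p+1}(s\lambda')\cdot\rho_\lambda m_{\mu_1+\mu_2-\theta,\nu}(s\lambda)\lesssim s^\theta\rho_\lambda m_{\mu_1+\mu_2-\theta,\nu}(s\lambda).
\]
Terms in which both frequencies are $\sim\lambda'\gtrsim\lambda$ contribute
\[
\lambda^{n/2}\sum_{\lambda'\gtrsim\lambda}\rho_{\lambda'}^2\,m_{\mu_1+\mu_2,\nu_1+\nu_2}(s\lambda').
\]
As $2n+1<2a_0$, this sum is bounded by its term $\lambda'=\lambda$, which was just estimated. So far we have not used $\theta\leq\mu_2$ or $\nu_1\leq\nu$. The remaining terms are symmetric to the first ones.

(3) The commutator with $A_{<\lambda/16}$ and the term $A_{\geq\lambda/16}\,s\partial_iP_\lambda Y$ are bounded by $\|s\partial_xA\|_{L^\infty}\sum_{\lambda'\sim\lambda}\|Y\|_{\lambda'}$. Moreover $\|s\partial_xA\|_{L^\infty}\lesssim s^{1/2}|A|_{0,p}$ by \eqref{eq:sob}. What remains is $\sum_{\lambda'\geq\lambda/16}P_\lambda(A_{\lambda'}\,s\partial_iY_{\lesssim\lambda'})$. Its norm is at most $C\|Y\|_{L^\infty}\sum s\lambda'\|A\|_{\lambda'}$, which gives the first bound. It consists of the first two types of terms in (2), with $f=s\partial_iY$, $(\mu_1,\nu_1)=(\mu+1,\nu+1)$, $h=A$ and $(\mu_2,\nu_2)=(0,p)$. Taking $\theta=\hf$ gives the second bound.
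\end{proof}

\subsection{Expansions with rough coefficients}
A \emph{term of order} $j\in\{0,\dots,n+1\}$ is a finite sum
\[
f_j=s^j\sum_m\log^m(s\Lambda)\,q_m,\qquad\sup_\lambda\frac{\|q_m\|_\lambda}{\lambda^j\rho_\lambda}<\infty,
\]
with only $m=0$ allowed if $j=0$. The suprema define its norm, and $q_0$ is its \emph{renormalized coefficient}. The number of logarithms that occur below is bounded in terms of $n$. A term of order $j$ is $s^j$ times a polynomial in $\log s$. Conversely, by equivalence of norms on polynomials, such an expression is a term if $\|f_j(s)\|_\lambda\lesssim\rho_\lambda$ for $\hf\leq s\lambda\leq1$ (and it has no logarithm if $j=0$). We have $f_0\in\X^{0,0}$ and $f_j\in\X^{j-\epsilon,j+\epsilon}$ for all $\epsilon>0$.

Let $\R$ be the space of sums of terms, in which orders $\geq n+2$ are discarded. By Lemma~\ref{le:prod}(2) with $\nu=\nu_1+\nu_2$, it is a graded algebra. The operator $\vt$ preserves orders, while $s\nabla$ and $s$ raise them by one. Smooth maps act on $\R$ by Taylor expansion about the term of order $0$. Smooth coefficients are dense after decreasing $a_0$. So differential identities that hold for smooth coefficients, such as the Bianchi identity, hold in $\R$. On terms of order $j$, the operator $\vt-j'$ is invertible if $j'\neq j$. For $j'=j\geq1$ it is onto, and a preimage is fixed by its renormalized coefficient.

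Fix $\psi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,2]$, and put $f^\sharp=\psi(s\Lambda)f$. Then $f_j^\sharp$ is smooth for $s>0$. Together with all its $D$-derivatives it lies in $\X^{\max(j-\epsilon,0),0}$, and $f_j-f_j^\sharp\in\X^{\mu,j+\epsilon}$ for every $\mu$. For non-integer $\mu\in(0,n+2)$ let
\[
\A^{\mu,\nu}=\{f=\hat f^\sharp+r:\ \hat f\in\R\text{ has only orders}<\mu,\ r\in\X^{\mu,\nu}\},
\]
with the sum of the two norms. The \emph{expansion} $\hat f$ is determined by $f$.

\begin{lemma}[Algebra properties]\label{le:alg}
Let $\mu,\mu'\in(0,n+2)$ be non-integers, $0\leq\nu_1\leq p+1$ and $\nu_1\leq\nu\leq p+2$. Let $f\in\A^{\mu,\nu_1}$ and $h\in\A^{\mu,\nu}$.
\begin{enumerate}
\item We have $fh\in\A^{\mu,\nu}$. If also $f\in\X^{\hf,\nu_1}$ and $h\in\X^{\hf,\nu}$, then $fh\in\A^{\mu',\nu}$ for $\mu'\leq\mu+\hf$.
\item We have $s\nabla h\in\A^{\mu',\nu+1}$ for $\mu'\leq\mu+1$.
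\item If $F$ is smooth on a fiberwise convex open set containing the closure of the range of $f$, then $F(f)\in\A^{\mu,\nu_1}$.
\end{enumerate}
These operations commute with taking expansions and are Lipschitz on bounded sets (in (3), for ranges in a fixed compact set).
\end{lemma}

\begin{proof}
(1) Write $f=\hat f^\sharp+r$ and $h=\hat h^\sharp+r'$. By Lemma~\ref{le:prod}(2), $rh$ and $\hat f^\sharp r'$ lie in $\X^{\mu,\nu}$. Under the extra hypothesis $\hat f$ has no term of order $0$, and they lie in $\X^{\mu+\hf,\nu}$. It remains to treat $f_i^\sharp h_j^\sharp$, for any $\mu'$. If $i+j>\mu'$, it lies in $\X^{\mu',0}$. If $i+j<\mu'$, then
\[
f_ih_j-f_i^\sharp h_j^\sharp=(f_i-f_i^\sharp)h_j+f_i^\sharp(h_j-h_j^\sharp)\in\X^{\mu',n+2}.
\]
So $f_i^\sharp h_j^\sharp-(f_ih_j)^\sharp$ lies in $\X^{\mu',n+2}\cap\X^{0,0}\subset\X^{\mu',0}$.

(2) In the same way $s\nabla h_j^\sharp-(s\nabla h_j)^\sharp\in\X^{\mu',0}$.

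(3) Let $\theta=\min(\mu,\hf)$, so that $f-f_0\in\X^{\theta,\nu_1}$. Expand $F$ about $f_0$ up to an order $L$ with $L\theta\geq\mu$. The Taylor polynomial is covered by (1) and Lemma~\ref{le:prod}(1). The remainder $G(f_0,f)(f-f_0)^L$ lies in $\X^{\mu,\nu_1}$. Lipschitz continuity follows from $F(f)-F(f')=G(f,f')[f-f']$.
\end{proof}

Below, $V$ is one of the numbers $0$, $n-1$, $2(n-2)$. The roots of $\tau^2-n\tau+V$ are then $\{0,n\}$, $\{1,n-1\}$, $\{2,n-2\}$, respectively.

\begin{lemma}[Inversion of the indicial operator]\label{le:ode}
Let $y\in\X^{0,\nu}$ and $\vt y\in\X^{0,\nu+1}$. Suppose $f=(\vt^2-n\vt+V)y$ lies in $\A^{\mu,\nu'}$ and has no term of order $0$. Then $y\in\A^{\mu,\nu}$ and $\vt y\in\A^{\mu,\nu+1}$, with linear bounds. The expansion of $\vt y$ is $\vt\hat y$, and $\hat y$ solves the equation formally.
\end{lemma}

\begin{proof}
Only the region $z=s\lambda\leq z_\lambda=\min(1,s_0\lambda)$ matters. There the $\lambda$-th piece of $f$ is a sum of functions $z^j\log^mz$, $0<j<\mu$, with coefficients of size $O(\rho_\lambda)$ in $L^2$, plus $O(\rho_\lambda z^\mu)$. Solve for the sum explicitly. Solve for the remainder by variation of constants, integrating from $0$ for roots below $\mu$ and from $z_\lambda$ for roots above $\mu$. This gives a particular solution of the same form. It differs from the piece of $y$ by a homogeneous solution, whose coefficients are $O(\rho_\lambda)$ by the bounds at $z_\lambda$. The root $0$ is simple, so there is no logarithm at order $0$. Finally, $\log(\Lambda/\lambda)$ is bounded on the $\lambda$-th piece.
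\end{proof}

\section{Gauge-fixed Einstein equation and stability}\label{se:st}
We write
\[
\bar g=s^2g=(u-1)\,\dd s^2+2\,\dd s\otimes_sv+H
\]
and use the variables
\[
U=(u,v,w),\quad w=e^{-\frac u{n-2}}H,\qquad\Pi U=(u,v),\qquad Z=(\vt U,\ s\nabla U,\ \Pi U,\ s).
\]
The unknown $U$ takes values in the fiberwise convex set $\mathcal U=\{u<1,\ w>0\}$. Barred operations refer to $\bar g$. Let $W^\mu=\bar g^{\alpha\beta}(\bar\Gamma^\mu_{\alpha\beta}-\Gamma^\mu_{\alpha\beta})$, where $\Gamma$ belongs to $-\dd s^2+\sigma$. The gauge vector field is
\[
\Upsilon=W+\tfrac{n-1}s(\bar\nabla s+\partial_s).
\]
For a function $f$, or for the tension field of a map $f$ into $(X,\sigma)$,
\begin{equation}\label{eq:box}
\Box_gf=s^2\bar g^{\alpha\beta}\nabla_\alpha\nabla_\beta f+(n-1)\vt f-s^2\Upsilon f.
\end{equation}
Thus $\Upsilon=0$ means that $\Box_gs=(n-1)s$ and that the projection to $X$ is a wave map. We define
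\begin{align*}
\mathcal E&=\Ric g-ng-\tfrac12s^2\mathcal L_\Upsilon g,\\
P_U&=\vt^2-n\vt+V-2A^is\nabla_i\vt-A^{ij}s^2\nabla_i\nabla_j,
\end{align*}
with $A^i=-\bar g^{0i}/\bar g^{00}$ and $A^{ij}=-\bar g^{ij}/\bar g^{00}$. The matrix $A^{ij}$ is positive definite, and $A^i=0$ if $\Pi U=0$. On the components $u,v,w$ we take $V=2(n-2),\ n-1,\ 0$. On a pair consisting of a function and a spatial vector field, such as $(\Upsilon^0,\Upsilon^i)$, we take $V=n-1,\ 0$.

\begin{proposition}[Structure]\label{prop:str}
\leavevmode
\begin{enumerate}
\item The equation $\mathcal E=0$ is equivalent to $\PP(U):=P_UU-F(U)[Z,Z]=0$ for a smooth $F$.
\item If $\PP(U)=0$, then $P_U\Upsilon=B_1D\Upsilon+B_0\Upsilon$, where $B_1=G(U)[Z]$ and $B_0=G(U)[Z]+G(U)[DZ]+G(U)[Z,Z]$.
\item For any $U,U'$ and $y=U-U'$,
\begin{equation}\label{eq:diff}
\PP(U)-\PP(U')=P_Uy+B_1(Dy,\Pi y)+B_0y,
\end{equation}
where $B_1=G(U,U')[Z+Z']$ and $B_0=G(U,U')[s\nabla Z']+G(U,U')[Z',Z']$.
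\end{enumerate}
\end{proposition}

\begin{proof}
(1) The conformal transformation law and the definition of $\Upsilon$ give
\begin{align*}
\Ric g-ng&=\overline{\Ric}+\tfrac{n-1}s\bar\nabla^2s+\Big(\tfrac1s\bar\Box s-\tfrac n{s^2}(1+\bar g^{00})\Big)\bar g,\\
\tfrac12s^2\mathcal L_\Upsilon g&=\tfrac12\mathcal L_W\bar g+\tfrac{n-1}s\big(\bar\nabla^2s+\tfrac12\partial_s\bar g\big)-\tfrac{n-1}{s^2}\,\dd s\otimes_s(u\,\dd s+v)-\tfrac1s\Upsilon^0\bar g.
\end{align*}
The Hessians cancel, and $\bar\Box s+\Upsilon^0=\frac{n-1}s(1+\bar g^{00})$ because $\bar\Box s=-W^0$. By DeTurck's formula, $\overline{\Ric}-\hf\mathcal L_W\bar g$ equals $-\hf\bar g^{\alpha\beta}\nabla_\alpha\nabla_\beta\bar g$, plus a quadratic form in $\nabla_\alpha\bar g$, plus a smooth function of $\bar g$. Hence
\begin{multline*}
2s^2\mathcal E=-s^2\bar g^{\alpha\beta}\nabla_\alpha\nabla_\beta\bar g-(n-1)\vt\bar g\\
+2(n-1)\,\dd s\otimes_s(u\,\dd s+v)-2(1+\bar g^{00})\bar g+G(U)[Z,Z].
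\end{multline*}
Now $1+\bar g^{00}=-u+O(|\Pi U|^2)$. Divide by $-\bar g^{00}$ and put $P^0=P_U-V$. Modulo terms $G(U)[Z,Z]$, the three components become
\[
P^0u+2(n-2)u,\qquad P^0v+(n-1)v,\qquad P^0H+2uH.
\]
Modulo such terms we also have $P^0w=e^{-u/(n-2)}\big(P^0H-\frac1{n-2}HP^0u\big)$. So the term $2uH$ cancels in the equation for $w$.

(2) By the Bianchi identity, $\dv_gS=0$ for the trace reversal $S$ of $s^2\mathcal L_\Upsilon g$. Here
\begin{gather}
S=\mathcal L_\Upsilon\bar g-(\overline{\dv}\,\Upsilon)\bar g+\tfrac{n-1}s\Upsilon^0\bar g,\notag\\
s^{-2}\dv_gS=\overline{\dv}\,S-\tfrac{n-1}sS(\bar\nabla s,\cdot)+\tfrac1s(\overline{\tr}\,S)\,\dd s.\label{eq:div}
\end{gather}
On substitution, the terms containing $\overline{\dv}\,\Upsilon$ or $\langle\bar\nabla_{\!\cdot}\Upsilon,\bar\nabla s\rangle$ cancel. This leaves
\[
\bar\Box\Upsilon-\tfrac{n-1}s\bar\nabla_{\bar\nabla s}\Upsilon+\big(\overline{\Ric}+\tfrac{n-1}s\bar\nabla^2s\big)\Upsilon+\tfrac{n-1}{s^2}\Upsilon^0\,\bar\nabla s=0.
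\]
Multiply by $s^2/\bar g^{00}$ and use $\bar\nabla s=-\partial_s+O(|\Pi U|)$. For $U\in C^0H^k\cap C^1H^{k-1}$ the computation holds in distributions, by density, since $k-1>\frac n2$.

(3) Subtract the two expressions, taking $F$ symmetric.
\end{proof}

\subsection{Energy estimates}
We use two families of norms, the second for $\kappa\in\{-1,0,1\}$:
\begin{align*}
E[y]&=|y|_{0,p}+|\vt y|_{\hf,p+1}+|\Pi y|_{\hf,p},\\
N_\kappa[y]&=|s^\kappa y|_{\ell,p+\kappa}+|s^\kappa\vt y|_{\ell,p+\kappa+1}.
\end{align*}
For $s>0$, $E$ measures regularity $H^k\times H^{k-1}$, and $N_\kappa$ measures $H^{k-\kappa}\times H^{k-\kappa-1}$. They control $|Dy|_{\hf,p+1}$ and $|s^\kappa Dy|_{\ell,p+\kappa+1}$, respectively. Put $\beta(s)=\|Z(s)\|_{L^\infty}$. By \eqref{eq:sob},
\begin{equation}\label{eq:beta}
s\leq\beta\lesssim s^{1/2}|Z|_{\hf,p+1}\lesssim s^{1/2}(1+E[U]).
\end{equation}

\begin{proposition}[Linear estimates]\label{prop:lin}
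Let $U$ take values in a compact set $\mathcal K\subset\mathcal U$. The following hold with $C=C(\mathcal K)$.
\begin{enumerate}
\item (Toward the boundary.) For $s\leq s'$,
\[
E[y](s)\leq CE[y](s')+C\int_s^{s'}\Big(\beta E[y]+\|Dy\|_{L^\infty}(1+E[U])+|P_Uy|_{\hf,p+1}\Big)\frac{\dd t}t.
\]
\item (From the boundary.) Let $E[U]\leq M$ on $(0,s_1]$, with $s_1$ small in terms of $M$ and $\mathcal K$. If $N_\kappa[y]$ is bounded and $P_Uy=f+f'$, then
\[
\sup N_\kappa[y]\leq Cs_1^{1/2}\sup s^{-1/2}|s^\kappa f|_{\ell,p+\kappa+1}+C\sup|s^\kappa f'|_{\ell+\hf,0},
\]
where the suprema are over $(0,s_1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y_\lambda$ be a Euclidean Littlewood--Paley piece of a localized component of $y$. Extend the coefficients to $\mathbb R^n$ so that they are constant outside a compact set. Then
\[
\big(\vt^2-n\vt+V-2A^is\partial_i\vt-A^{ij}s^2\partial_i\partial_j\big)y_\lambda=h_\lambda .
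\]
Here $h_\lambda$ consists of a piece of $P_Uy$, a piece of $sG(U)[Dy]$ coming from the cutoff and the Christoffel symbols, and commutators as in Lemma~\ref{le:prod}(3) with $Y$ a localization of $Dy$. Write $z=s\lambda$ and $\|\cdot\|=\|\cdot\|_{L^2}$.

\emph{Region $z\geq1$.} Since $2p=n-1$, the function $\tilde y=s^{-p}y_\lambda$ satisfies
\[
\big(\partial_s^2-2A^i\partial_i\partial_s-A^{ij}\partial_i\partial_j\big)\tilde y=s^{-p-2}h_\lambda+O(s^{-2})\tilde y+O(\beta/s)\partial_x\tilde y.
\]
The energy $\int|\partial_s\tilde y|^2+A^{ij}\partial_i\tilde y\,\partial_j\tilde y$ is comparable to $\lambda^{2p+2}\mathfrak n^2$, where $\mathfrak n=z^{-p}\|y_\lambda\|+z^{-p-1}\|\vt y_\lambda\|$. The first derivatives of the coefficients are $O(\beta/s)$. The term $O(s^{-2})\tilde y$ is removed by Gr\"onwall's inequality, as $\int_{1/\lambda}^\infty\lambda^{-1}s^{-2}\dd s=1$. So, in either direction of time,
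\begin{equation}\label{eq:high}
\mathfrak n(s)\leq C\mathfrak n(s')+C\Big|\int_s^{s'}\big(\beta\mathfrak n+z^{-p-1}\|h_\lambda\|\big)\frac{\dd t}t\Big|.
\end{equation}

\emph{Region $z\leq1$.} Here we use the ordinary differential equation
\[
(\vt^2-n\vt+V)y_\lambda=h_\lambda+O\big(z\|\vt y_\lambda\|+z^2\|y_\lambda\|\big).
\]
For (1), let $\mathfrak n=\|y_\lambda\|+z^{-1/2}\|\vt y_\lambda\|$, and add $z^{-1/2}\|y_\lambda\|$ if $V>0$. If $V>0$, both roots are at least $1$, so homogeneous solutions decay faster than $z^{1/2}$. If $V=0$, the equation is of first order for $\vt y_\lambda$, with root $n$, and $y_\lambda$ is found by integration. In both cases
\[
\mathfrak n(s)\leq C\mathfrak n(s')+C\int_s^{s'}\big(z\mathfrak n+z^{-1/2}\|h_\lambda\|\big)\frac{\dd t}t,\qquad s\leq s'.
\]
Gr\"onwall's inequality removes the term $z\mathfrak n$. Combine this with \eqref{eq:high}, divide by $\rho_\lambda$ and take the supremum. Now bound $h_\lambda$ by Lemma~\ref{le:prod}(1), the first bound of Lemma~\ref{le:prod}(3), and
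\begin{equation}\label{eq:GU}
|G(U)|_{\hf,p+1}\leq s^{-1/2}|G(U)|_{0,p}\leq Cs^{-1/2}(1+E[U]).
\end{equation}
This proves (1).

For (2), note that $s^{-\kappa}m_{\ell,p+\kappa}(z)=\lambda^\kappa m_{\ell-\kappa,p}(z)$ and $\ell-\kappa>n$. From time $s'$ to time $s\geq s'$, homogeneous solutions grow at most by $C(s/s')^n$. The data at $s'$ are $O(s'^{\ell-\kappa})$, so their contribution vanishes as $s'\to0$. With $\mathfrak n=z^{\kappa-\ell}(\|y_\lambda\|+\|\vt y_\lambda\|)$, Gr\"onwall's inequality gives $\mathfrak n(s)\leq C\int_0^sz^{\kappa-\ell}\|h_\lambda\|\frac{\dd t}t$. Together with \eqref{eq:high},
\[
\sup N_\kappa[y]\leq C\sup_\lambda\int_0^{s_1}\Big(\beta N_\kappa[y]+\frac{\|t^\kappa h_\lambda\|}{\rho_\lambda m_{\ell,p+\kappa+1}(t\lambda)}\Big)\frac{\dd t}t.
\]
By \eqref{eq:beta} and Lemma~\ref{le:prod}(2),(3), the $\beta$ term, the localization terms and the commutators contribute at most $C(M)s_1^{1/2}\sup N_\kappa[y]$, which is absorbed. The contribution of $f$ is as stated. For $f'$, use that $m_{\ell+\hf,0}/m_{\ell,p+\kappa+1}$ is integrable on $(0,\infty)$ against $\dd z/z$.
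\end{proof}

\subsection{Stability}
\begin{definition}
The set $\M^k(s_0)$ consists of the metrics on $(0,s_0]\times X$ with the following properties.
\begin{enumerate}
\item $U\in C^0((0,s_0];H^k)\cap C^1((0,s_0];H^{k-1})$, $\Ric g=ng$ and $\Upsilon=0$.
\item $U$ takes values in a compact subset of $\mathcal U$, and $\|Z\|_{L^\infty}=O(s^{1/2})$.
\end{enumerate}
The set $\mathcal C^k$ of Cauchy data at $s=s_0$ consists of pairs $(\gamma,K)\in H^k\times H^{k-1}$ solving the constraint equations for \eqref{eq:E}, together with $(u,v)\in H^k$, $u<1$.
\end{definition}

Condition (2) holds for example if $\bar g$ is $C^1$ up to $\I^+$ and equals $-\dd s^2+g_{(0)}$ there. As usual, $\Upsilon=0$ determines $\partial_su$ and $\partial_sv$ at $s_0$. This identifies $\mathcal C^k$, in a locally bi-Lipschitz way, with a set of pairs $(U,\partial_sU)\in H^k\times H^{k-1}$.

On compact subintervals of $(0,s_0]$, the equation $\PP(U)=0$ is a regular quasilinear wave system. There we use the \emph{classical theory} \cite{HKM,IT,Ri2}, meaning the following facts for $k>\frac n2+1$. The system is locally well posed in $C^0H^k\cap C^1H^{k-1}$, with continuous dependence on the data. A solution continues, and keeps any higher regularity of its data, as long as it stays in a compact subset of $\mathcal U$ and has bounded first derivatives. Its distance from a nearby smooth solution is comparable to the distance of the data. For data in $\mathcal C^k$ it satisfies $\Upsilon=0$ and \eqref{eq:E}. In particular, an element of $\M^k(s_0)$ with smooth data lies in $\M^{k'}(s_0)$ for all $k'$. We then call it smooth.

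\begin{theorem}[Stability]\label{thm:stab}
Let $g_*\in\M^k(s_0)$. Every datum in $\mathcal C^k$ close enough to that of $g_*$ belongs to exactly one $g\in\M^k(s_0)$, and $g$ is future causally geodesically complete. Uniformly in this neighborhood and in the profile,
\begin{equation}\label{eq:Ebd}
\sup E[U]\leq C(1+E[U](s_0)).
\end{equation}
If $g_*$ is smooth and $E[U-U_*](s_0)\leq1$, then $\sup E[U-U_*]\leq CE[U-U_*](s_0)$.
\end{theorem}

\begin{proof}
Let $U$ solve $\PP(U)=0$ with values in $\mathcal K$. By Lemma~\ref{le:prod}(1) and \eqref{eq:GU},
\[
|F(U)[Z,Z]|_{\hf,p+1}\leq C(\beta+s^{-1/2}\beta^2)(1+E[U]).
\]
Proposition~\ref{prop:lin}(1) and Gr\"onwall's inequality give, for $s\leq s'$,
\begin{equation}\label{eq:gron}
1+E[U](s)\leq C_0(1+E[U](s'))\exp\Big(C_0\int_s^{s'}(\beta+t^{-1/2}\beta^2)\frac{\dd t}t\Big).
\end{equation}
To ensure that $E[U]$ is locally bounded in this argument, first use the profile $\max(\rho_\lambda,\epsilon\lambda^{-a})$ and then let $\epsilon\to0$. The integral is bounded if $\beta=O(s^{1/2})$, so \eqref{eq:Ebd} holds for $g_*$.

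Now take $\rho_\lambda=\lambda^{-a_0}$, for which $E[U]$ is continuous in $s$. Let $M=1+\sup E[U_*]$, and let $\mathcal K$ be a compact neighborhood of the range of $U_*$. By the classical theory, for any $s_1>0$, data close enough to those of $g_*$ have a solution on $[s_1,s_0]$ that is close to $U_*$, with $1+E[U](s_1)\leq2M$. Suppose $1+E[U]\leq4C_0M$ on $[s,s_1]$. Then $\beta\leq C(M)t^{1/2}$ there, by \eqref{eq:beta}. If $s_1$ is small, $U$ therefore stays in the interior of $\mathcal K$ and the exponential in \eqref{eq:gron} is at most $\frac32$. This improves the bound to $3C_0M$. So the solution exists on $(0,s_0]$ and $\beta\leq Cs^{1/2}$ uniformly. Then \eqref{eq:gron} gives \eqref{eq:Ebd} for every profile.

If $g_*$ is smooth, \eqref{eq:Ebd} with larger $k$ and $a_0$ gives $\nabla Z_*\in\X^{\hf,p+1}$. In \eqref{eq:diff} with $U'=U_*$ we then have $|B_1|_{\hf,p+1}\lesssim1$ and $|B_0|_{\hf,p+1}\lesssim s^{1/2}$. By Lemma~\ref{le:prod}(2) and \eqref{eq:sob}, the integrand in Proposition~\ref{prop:lin}(1) for $y=U-U_*$ is $O(t^{1/2}E[y])$. Gr\"onwall's inequality gives the last claim.

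For completeness, let $f=1/s$. Its $g$-Hessian is $-s^{-2}\bar\nabla^2s+s^{-1}\bar g^{00}g$, and $\bar\nabla^2s=O(s^{-1/2})$. Along a future causal geodesic, $\dot f>0$ and all components of the velocity are $O(|\dot s|)$. So $\ddot f\leq Cf+Cf^{-3/2}\dot f^2$. Integrating with respect to $f$ gives $\dot f\leq Cf$. Hence $s=0$ is not reached at finite affine parameter.
\end{proof}

\section{Expansion at the conformal boundary}\label{se:ex}
\subsection{Formal solutions}
A \emph{formal metric} is $g=s^{-2}\bar g$ with $\bar g\in\R$, whose term of order $0$ is $-\dd s^2+g_{(0)}$ for a Riemannian metric $g_{(0)}$. Then $\mathsf E=s^2(\Ric g-ng)$, $s\Upsilon$ and $\PP(U)$ are elements of $\R$. We call $g$ \emph{vacuum} if $\mathsf E=0$.

We first carry out the recursion of \cite{FG} in $\R$. If $u=v=0$, then with $'=\partial_s$ and operations taken with respect to $H$,
\begin{align*}
2\mathsf E_{ij}&=s^2\big(H''-H'H^{-1}H'+\tfrac12(\tr H')H'+2\Ric H\big)-s\big((n-1)H'+(\tr H')H\big),\\
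2\mathsf E_{0i}&=s^2(\dv H'-\dd\tr H').
\end{align*}
The term $H_j$ enters the order $j$ part of $2\mathsf E_{ij}$ through $\vt(\vt-n)$ on its trace-free part and $\vt(\vt-2n)$ on its trace. As $n+1<2n$, the solutions of $\mathsf E_{ij}=0$ in $\R$ are therefore
\begin{equation}\label{eq:FGR}
H=\sum_{j<n}s^jg_{(j)}+s^n\big(\log(s)\,\mathcal O+g_{(n)}+c\,g_{(0)}\big)+H_{n+1}.
\end{equation}
Here $g_{(j)}$ for $j<n$, $\mathcal O$ and $c$ are computed from $g_{(0)}$. The tensor $g_{(n)}$ is trace-free and otherwise arbitrary, and $H_{n+1}$ is determined by $g_{(0)}$ and $g_{(n)}$. By parity, $g_{(j)}=0$ for odd $j<n$, and $\mathcal O=0$, $c=0$ for odd $n$. For even $n$, $\mathcal O$ is a nonzero constant times the obstruction tensor \cite{FG}. The order $n$ part of \eqref{eq:FGR} is a term of $\R$ exactly when
\[
g_{(n)}^{\mathrm{ren}}:=g_{(n)}-(\log\Lambda)\mathcal O
\]
satisfies $\|g_{(n)}^{\mathrm{ren}}\|_\lambda\lesssim\lambda^n\rho_\lambda$.

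Now use the Bianchi identity and \eqref{eq:div}. Once $\mathsf E_{ij}=0$, the lowest order terms of $(\mathsf E_{00},\mathsf E_{0i})$ are annihilated by $\vt-2n$ and $\vt-n-1$, respectively. Hence $\mathsf E_{00}=0$, and $\mathsf E_{0i}$ is a term of order $n+1$ without logarithms. By the formula above,
\[
\mathsf E_{0i}=\tfrac n2s^{n+1}\big(\dv_{g_{(0)}}g_{(n)}-\mathcal D\big)_i,
\]
where $\mathcal D$ is computed from $g_{(0)}$ and vanishes for odd $n$.

\begin{definition}
The space $\mathcal S^k$ of scattering data consists of pairs of a Riemannian metric $g_{(0)}\in H^a$ and a symmetric tensor $g_{(n)}\in L^2$ with
\[
\tr_{g_{(0)}}g_{(n)}=0,\qquad\dv_{g_{(0)}}g_{(n)}=\mathcal D,\qquad g_{(n)}^{\mathrm{ren}}\in H^{a-n}.
\]
Distances are measured by $(g_{(0)},g_{(n)}^{\mathrm{ren}})\in H^a\times H^{a-n}$. The \emph{gauge data} $\zeta$ of a formal metric are the renormalized coefficients of order $n-2$ in $u$ and of order $n-1$ in $v$. Their space is $\mathcal G^k=H^{a-n+2}(X)\times H^{a-n+1}(X;T^*X)$. We call $(g_{(0)},g_{(n)},\zeta)$ the \emph{asymptotic data}.
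\end{definition}

A \emph{formal diffeomorphism} is an expression
\begin{equation}\label{eq:Phi}
\Phi(s,x)=\big(s(1+\phi),\ \exp^\sigma_x(s\xi)\big),
\end{equation}
where the function $\phi$ and the vector field $\xi$ lie in $\R$ and have no term of order $0$. In a chart it reads $(s,x)+s\eta$ with $\eta$ of the same kind, and it acts on $\R$ by the finite sum
\begin{equation}\label{eq:taylor}
f\circ\Phi=\sum_\alpha\frac{\eta^\alpha}{\alpha!}\,s^{|\alpha|}\partial^\alpha f.
\end{equation}
Composition and inversion take finitely many operations in $\R$. By density, formal diffeomorphisms thus form a group, under which $\Ric$ and $\Box_g$ transform naturally.

\begin{lemma}[Normal forms]\label{le:nf}
A formal metric is brought to the form $u=v=0$ by a unique formal diffeomorphism. It is brought to the gauge $\Upsilon=0$, with any prescribed gauge data, by a unique formal diffeomorphism.

Define the scattering data of a formal vacuum metric by the first normal form. Then formal vacuum metrics with $\Upsilon=0$ correspond bijectively to their asymptotic data. For each profile, both directions are Lipschitz on bounded sets on which $g_{(0)}$ is uniformly positive.
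\end{lemma}

\begin{proof}
Suppose $(\phi,\xi)$ starts at order $j\geq1$. Modulo higher orders, pullback by \eqref{eq:Phi} changes $\bar g$ by
\[
\delta u=-2\vt\phi,\qquad\delta v=g_{(0)}(\vt+1)\xi,\qquad\delta H=-2\phi\,g_{(0)}.
\]
So $\delta u$ and $\delta v$ can be prescribed at order $j$, and they determine $(\phi,\xi)$ at that order. Induction on $j$ gives the first claim. Modulo higher orders again,
\begin{align*}
\delta(s\Upsilon^0)&=\tfrac12\vt(\delta u+\tr_{g_{(0)}}\delta H)-(n-1)\delta u=\tfrac12\big(\vt-(n-2)\big)\delta u,\\
\delta(s\Upsilon^i)&=-\big(\vt-(n-1)\big)\,g_{(0)}^{ij}\delta v_j.
\end{align*}
Thus $\Upsilon=0$ can be arranged order by order, and the only freedom lies in the two coefficients that form $\zeta$. The bijection now follows from \eqref{eq:FGR}. Each direction consists of finitely many locally Lipschitz operations.
\end{proof}

\subsection{Expansion of solutions}
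\begin{proposition}\label{prop:exp}
Let $\PP(U)=0$, with $U$ in a compact subset of $\mathcal U$ and $E[U]$ bounded. Then
\[
U\in\A^{\ell+\hf,p},\qquad Z\in\A^{\ell+\hf,p+1},\qquad DZ\in\A^{\ell+\hf,p+2},
\]
and $\PP(\hat U)=0$ in $\R$. On bounded sets of solutions, these elements depend on $U$ in a Lipschitz way with respect to $\sup E$. If $g\in\M^k(s_0)$, then $\hat g$ is a formal vacuum metric with $\Upsilon=0$.
\end{proposition}

\begin{proof}
Write the equation as
\[
(\vt^2-n\vt+V)U=s\nabla_i\big(2A^i\vt U+A^{ij}s\nabla_jU\big)+G(U)[Z,Z].
\]
The right side lies in $\X^{\hf,p+2}$. So Lemma~\ref{le:ode} gives $U\in\A^{\mu,p}$ and $Z\in\A^{\mu,p+1}$ for $\mu=\frac14$. Suppose this holds for some $\mu\leq\ell$. Both $Z$ and $G(U)Z$ lie in $\X^{\hf,p+1}$, so by Lemma~\ref{le:alg} the right side lies in $\A^{\mu+\hf,p+2}$. Lemma~\ref{le:ode} then raises $\mu$ by $\hf$, until $\mu=\ell+\hf$. The equation gives the claim for $\vt^2U$. All steps are Lipschitz. If $\Upsilon=0$, then $s\Upsilon$ has zero expansion, so $\hat g$ is vacuum by the definition of $\mathcal E$.
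\end{proof}

We define the asymptotic data of $g\in\M^k(s_0)$ to be those of $\hat g$. By \eqref{eq:env} and \eqref{eq:Ebd}, Proposition~\ref{prop:exp} applies with a summable profile. So these data lie in $\mathcal S^k\times\mathcal G^k$.

\subsection{Solutions with prescribed asymptotic data}
\begin{proposition}\label{prop:back}
For every element of $\mathcal S^k\times\mathcal G^k$ and all small $s_1$, there is a metric in $\M^k(s_1)$ with these asymptotic data. The bound on $s_1$ is uniform on bounded sets on which $g_{(0)}$ is uniformly positive. For any $s_0$, an element of $\M^k(s_0)$ is determined by its asymptotic data.
\end{proposition}

\begin{proof}
Choose a summable profile for the data by \eqref{eq:env}, and let $\hat U$ be given by Lemma~\ref{le:nf}. Then $\PP(\hat U)=0$ in $\R$.

\emph{Step 1. The gauge-fixed equation.} Let $U^\flat=\hat U^\sharp$. We use only that $U^\flat$ is smooth for $s>0$ and that $D^jU^\flat\in\A^{\ell+\hf,0}$ with expansion $D^j\hat U$ for $j\leq2$. Then $Z^\flat,s\nabla Z^\flat\in\X^{\hf,0}$. By Lemma~\ref{le:alg}, $e=\PP(U^\flat)$ has zero expansion, so $e\in\X^{\ell+\hf,0}$. Let $\|e\|$ be its norm there.

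For $s\geq\epsilon$ let $U^\epsilon$ solve $\PP(U^\epsilon)=0$ with the Cauchy data of $U^\flat$ at $s=\epsilon$. For $s\leq\epsilon$ put $U^\epsilon=U^\flat$. By \eqref{eq:diff}, $y=U^\epsilon-U^\flat$ satisfies
\[
P_{U^\epsilon}y=-B_1(Dy,\Pi y)-B_0y-1_{s>\epsilon}\,e.
\]
Suppose $N_0[y]\leq L$ on an initial part of $(0,s_1]$. There $E[U^\epsilon]$ and the $\X^{\hf,p+1}$ norms of $B_0,B_1$ are at most $C(L)$. Also $\|y\|_{L^\infty}\lesssim Ls^{1/2}$, so for small $s_1$ the values of $U^\epsilon$ lie in a compact set that does not depend on $L$. By Lemma~\ref{le:prod}(2) and Proposition~\ref{prop:lin}(2),
\[
\sup N_0[y]\leq C(L)s_1^{1/2}\sup N_0[y]+C\|e\|.
\]
Take $L=1+4C\|e\|$ and then $s_1$ small. By continuity, $U^\epsilon$ exists up to $s_1$ and $N_0[y]\leq2C\|e\|$. The profile is summable, so by Arzel\`a--Ascoli a subsequence converges in $C^0H^k\cap C^1H^{k-1}$ on compact intervals. The limit solves $\PP(U)=0$ and satisfies
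\begin{equation}\label{eq:N0}
\sup N_0[U-U^\flat]\leq2C\|e\|.
\end{equation}
Thus $E[U]$ is bounded, $\beta=O(s^{1/2})$, and $U$ has expansion $\hat U$.

\emph{Step 2. The gauge condition.} Since $s\Upsilon=G(U)[Z]$, Proposition~\ref{prop:exp} gives $s\Upsilon\in\A^{\ell,p+1}$ and $\vt(s\Upsilon)\in\A^{\ell,p+2}$. Both have zero expansion, so $N_1[\Upsilon]$ is bounded. In Proposition~\ref{prop:str}(2) we have $B_1\in\X^{\hf,p+1}$ and $B_0\in\X^{\hf,p+2}$. Lemma~\ref{le:prod}(2) gives
\[
|sP_U\Upsilon|_{\ell,p+2}\leq Cs^{1/2}N_1[\Upsilon].
\]
By Proposition~\ref{prop:lin}(2), $\sup N_1[\Upsilon]\leq Cs_1^{1/2}\sup N_1[\Upsilon]$. So $\Upsilon=0$ if $s_1$ is small, and then $g$ solves \eqref{eq:E}.

\emph{Step 3. Uniqueness.} Use the profile $\lambda^{-a_0}$. Two solutions with the same asymptotic data have the same expansion, by Lemma~\ref{le:nf}. So their difference $y$ has bounded $N_1[y]$. In \eqref{eq:diff} we again have $B_1\in\X^{\hf,p+1}$ and $B_0\in\X^{\hf,p+2}$. As in Step 2, $y=0$ near $\I^+$, and then everywhere by the classical theory.
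\end{proof}

\subsection{Construction of pullbacks}
We now show that the gauge data have no geometric meaning. Write $f=O_2(s^\alpha)$ if $\int_{s/2}^s\|f(t)\|_{L^2}^2\frac{\dd t}t\lesssim s^{2\alpha}$. By \eqref{eq:sob}, an element of $\A^{\ell,p+1}$ with zero expansion is $O_2(s^{n+\hf})$.

\begin{lemma}[Composition]\label{le:comp}
Let $\Phi$ be an actual map of the form \eqref{eq:Phi}. Suppose that $Y=(\phi,\xi,D\phi,D\xi)$ is continuous, lies in $\A^{\ell,p+1}$, and has the expansion belonging to a formal diffeomorphism $\hat\Phi$. Then $\Phi$ is a diffeomorphism between neighborhoods of $\I^+$, is $C^1$ up to $\I^+$, and is the identity there. For $f\in\A^{\ell,p+1}$ supported in a chart, there is $f^\Phi\in\A^{\ell,p+1}$ with expansion $\hat f\circ\hat\Phi$ such that $f\circ\Phi=f^\Phi+O_2(s^{n+\hf})$.
\end{lemma}

\begin{proof}
By \eqref{eq:sob}, $Y=O(s^{1/2})$, so $\dd\Phi=I+O(s^{1/2})$. This gives the first claim. It also shows that composition with $\Phi$ or $\Phi^{-1}$ preserves $O_2(s^{n+\hf})$. So we may replace $f$ by $\hat f^\sharp$, for which all $s^{|\alpha|}\partial^\alpha f$ are bounded and lie in $\A^{\ell,0}$. Let $f^\Phi$ be the sum \eqref{eq:taylor} over $|\alpha|\leq2n$. Lemma~\ref{le:alg} applies to it, and Taylor's remainder is $O(|\eta|^{2n+1})=O(s^{n+\hf})$.
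\end{proof}

\begin{proposition}[Uniqueness up to isometry]\label{prop:iso}
Let $g'\in\M^k(s_0)$. Let $g$ be either an element of $\M^k(s_0)$, or a smooth vacuum metric such that $\bar g$ has a differentiable asymptotic expansion in $s^j\log^ms$, $j\in\mathbb N_0$, with smooth coefficients and leading term $-\dd s^2+g_{(0)}$. If $g$ and $g'$ have the same scattering data, then $\Phi^*g'=g$ near $\I^+$ for a diffeomorphism $\Phi$ as in Lemma~\ref{le:comp} which is $C^2$ for $s>0$.
\end{proposition}

\begin{proof}
Use the profile $\lambda^{-a_0}$. By Lemma~\ref{le:nf}, $\hat\Phi^*\hat g'=\hat g$ for a formal diffeomorphism $\hat\Phi$.

\emph{Step 1. Solving for the gauge.} We seek $\Phi=(\tilde s,\tilde x)$ of the form \eqref{eq:Phi} such that $\Box_g\tilde s=(n-1)\tilde s$ and $\tilde x$ is a wave map. For $y=s(\phi,\xi)$, formula \eqref{eq:box} turns this into the semilinear system
\begin{equation}\label{eq:wm}
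s^{-1}P_Uy=G(U)[\Pi U,Y]+sG(U,Y)+G(U,Y)[s\Upsilon],
\end{equation}
where $U$ and $\Upsilon$ belong to $g$. Since $\hat g'$ satisfies the gauge condition, $\hat\Phi$ solves \eqref{eq:wm} in $\R$. Let $y^\flat=s(\hat\phi,\hat\xi)^\sharp$.

In the smooth case, $U,s\Upsilon\in\A^{\ell+\hf,0}$. So the error of $y^\flat$ in \eqref{eq:wm} lies in $\X^{\ell+\hf,0}$. In the other case $\Upsilon=0$, and the same holds once $U$ is replaced by $\hat U^\sharp$. This replacement changes the error by $U-\hat U^\sharp\in\X^{\ell,p}$ times factors in $\X^{\hf,p}$, hence by an element of $s^{1/2}\X^{\ell,p}$. In both cases $\Pi U$, $s$ and $s\Upsilon$ lie in $\X^{\hf,p}$. So, while $N_{-1}[y-y^\flat]$ is bounded, the right sides of \eqref{eq:wm} for $y$ and for $y^\flat$ differ by $O(s^{1/2}N_{-1}[y-y^\flat])$ in $|\cdot|_{\ell,p}$.

We can therefore repeat Step 1 of Proposition~\ref{prop:back} with $\kappa=-1$. The approximate solutions lie in $C^0H^{k+1}\cap C^1H^k$, because the coefficients of \eqref{eq:wm} lie in $C^0H^k$. They converge along a subsequence in every Sobolev space of order below $a_0-p+1$. We obtain a solution with $N_{-1}[y-y^\flat]$ bounded. Hence $Y\in\A^{\ell,p}$, and by the equation $DY\in\A^{\ell,p+1}$, with the expansions given by $\hat\Phi$. Since $a_0-p>\frac n2+1$, the map $\Phi$ lies in $C^2\cap H^3_{\mathrm{loc}}$ for $s>0$.

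\emph{Step 2. Comparison at the boundary.} The metric $\tilde g=\Phi_*g$ lies in $C^1\cap H^2_{\mathrm{loc}}$. It is vacuum and satisfies the gauge condition, so $\PP(\tilde U)=0$. By the chain rule, $(\tilde U,D\tilde U)\circ\Phi$ is a smooth function of $(U,DU,Y,DY)$. It therefore lies in $\A^{\ell,p+1}$, with expansion $(\hat U',D\hat U')\circ\hat\Phi$. In particular $\tilde Z=O(s^{1/2})$ pointwise. Lemma~\ref{le:comp}, applied to $(U',DU')$, shows that $q=\tilde U-U'$ and $Dq$ are $O_2(s^{n+\hf})$.

\emph{Step 3. An $L^2$ estimate.} Apply \eqref{eq:diff} to $\tilde U$ and $U'$. All lower order coefficients are $O(s^{1/2})$ pointwise, except the one containing $s\nabla Z'$. By Bernstein's inequality and \eqref{eq:sob}, $\|\nabla Z'\|_{L^n}\lesssim s^{1/2}$. Thus
\[
\|(s\nabla Z')q\|_{L^2}\lesssim s^{3/2}\|q\|_{L^{2n/(n-2)}}\lesssim s^{1/2}\|Dq\|_{L^2}.
\]
With $A=A(\tilde U)$, let
\[
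\mathfrak e=\int_X|\vt q|^2+A^{ij}s^2\langle\nabla_iq,\nabla_jq\rangle+\big\langle(V+\tfrac1{16})q,q\big\rangle.
\]
Integration by parts gives
\begin{align*}
\vt\mathfrak e&=\int_X\Big(2n|\vt q|^2+2A^{ij}s^2\langle\nabla_iq,\nabla_jq\rangle+\tfrac18\langle q,\vt q\rangle\Big)+O(s^{1/2})\mathfrak e\\
&\leq\big(2n+\tfrac14+Cs^{1/2}\big)\mathfrak e.
\end{align*}
So $\mathfrak e(s)\leq C(s/s')^{2n+\frac14}\mathfrak e(s')$ for $s'\leq s$. By Step 2, $\mathfrak e(s')=O(s'^{2n+1})$ along a sequence $s'\to0$. Hence $q=0$, that is, $\Phi_*g=g'$.
\end{proof}

\subsection{The scattering correspondence}
\begin{theorem}[Main result]\label{thm:main}
Let $X$ be closed of dimension $n\geq3$, and let $k>\frac n2+1$.
\begin{enumerate}
\item Every $g\in\M^k(s_0)$ has asymptotic data in $\mathcal S^k\times\mathcal G^k$. There is a diffeomorphism $\Phi$ between neighborhoods of $\I^+$, smooth for $s>0$, $C^1$ up to $\I^+$ and the identity there, such that
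\[
s^2\Phi^*g=-\dd s^2+\sum_{j<n}s^jg_{(j)}+s^n\big(\log(s)\,\mathcal O+g_{(n)}+c\,g_{(0)}\big)+O_2(s^{n+\hf}).
\]
\item Every element of $\mathcal S^k\times\mathcal G^k$ occurs for some $s_0$. Two solutions with the same $(g_{(0)},g_{(n)})$ are isometric near $\I^+$.
\item Fix $s_0$. Each $g\in\M^k(s_0)$ is determined by its Cauchy data, and also by its asymptotic data. These data fill open subsets of $\mathcal C^k$ and of $\mathcal S^k\times\mathcal G^k$, and the induced bijection is a homeomorphism. Near a smooth $g_*$, the distances of the two kinds of data from those of $g_*$ are comparable.
\item Let $g\in\M^k(s_0)$ and $k'>k$. Its Cauchy data lie in $\mathcal C^{k'}$ if and only if its asymptotic data lie in $\mathcal S^{k'}\times\mathcal G^{k'}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The first claim was noted after Proposition~\ref{prop:exp}. Let $(\hat\phi,\hat\xi)$ give the first normal form of Lemma~\ref{le:nf}, and define $\Phi$ by $(\hat\phi,\hat\xi)^\sharp$. The tensor $s^2\Phi^*g$ is linear in $\bar g\circ\Phi$, with coefficients that are smooth in $Y$. By Lemmas~\ref{le:comp} and \ref{le:alg} it equals $f+O_2(s^{n+\hf})$, where $f\in\A^{\ell,p+1}$ has the expansion $-\dd s^2+H$ from \eqref{eq:FGR}. After subtracting the terms of order at most $n$ from $f$, we are left with an element of $\X^{n+\hf,n+\hf}$. Now apply \eqref{eq:sob}.

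(2) This is contained in Propositions~\ref{prop:back} and \ref{prop:iso}.

(3) Injectivity follows from the classical theory and Proposition~\ref{prop:back}. The set of Cauchy data is open by Theorem~\ref{thm:stab}.

Let the Cauchy data of $g_j$ converge to those of $g$. It suffices to prove that every subsequence has a further subsequence along which the asymptotic data converge to those of $g$. We may thus assume that the distances of the Cauchy data from their limit are summable. By \eqref{eq:env}, one summable profile then bounds all of them. By \eqref{eq:Ebd} and Proposition~\ref{prop:exp}, the $U_j$ are bounded in $\A^{\ell,p}$. Along a subsequence, each Littlewood--Paley piece of $\hat U_j$ converges. The limit is $\hat U$, because $U_j\to U$ locally in $s$ and expansions are unique. Since $\lambda^{a_0}\rho_\lambda\to0$, we get $\hat U_j\to\hat U$ in the norm of the profile $\lambda^{-a_0}$. By Lemma~\ref{le:nf}, the asymptotic data converge in that norm. They are bounded by the summable profile, so they converge in $\mathcal S^k\times\mathcal G^k$.

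Conversely, let $d_j\to d$ in $\mathcal S^k\times\mathcal G^k$, where $d$ belongs to $g\in\M^k(s_0)$. Pass to a subsequence with a common summable profile. As before, the formal solutions $\hat U_j$ converge to $\hat U$ in the norm of the profile $\lambda^{-a_0}$. Proposition~\ref{prop:back} gives solutions $U_j$ on a common interval $(0,s_1]$, with the uniform bound \eqref{eq:N0}. A subsequence converges in $C^0H^k\cap C^1H^{k-1}$ on compact intervals. The limit lies in $\M^k(s_1)$ and has expansion $\hat U$, so it is $g$. By the classical theory, for large $j$ the $U_j$ extend to $s_0$ and their Cauchy data converge. This proves that the set of asymptotic data is open and that the inverse map is continuous.

Now let $g_*$ be smooth. If the Cauchy data are at distance $\epsilon$, choose the profile by \eqref{eq:env} so that $E[U-U_*](s_0)\lesssim\epsilon$. Theorem~\ref{thm:stab}, Proposition~\ref{prop:exp} and Lemma~\ref{le:nf} show that the asymptotic data are at distance $O(\epsilon)$. If instead the asymptotic data are at distance $\epsilon$, choose the profile so that $\hat U-\hat U_*=O(\epsilon)$ in $\R$. Proposition~\ref{prop:exp} with larger $k$ and $a_0$ gives $D^jU_*\in\A^{\ell+\hf,0}$ for $j\leq2$. So Step 1 of Proposition~\ref{prop:back} applies to
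\[
U^\flat=U_*+(\hat U-\hat U_*)^\sharp .
\]
Here $e=\PP(U^\flat)-\PP(U_*)$ has norm $O(\epsilon)$, by Lemma~\ref{le:alg}. By \eqref{eq:N0} and uniqueness, $E[U-U_*](s_1)\lesssim\epsilon$. The classical theory carries this bound to $s_0$.

(4) If the Cauchy data lie in $\mathcal C^{k'}$, then $g\in\M^{k'}(s_0)$ by the classical theory, and (1) applies. If the asymptotic data lie in $\mathcal S^{k'}\times\mathcal G^{k'}$, they belong to an element of $\M^{k'}(s_1)$. This element equals $g$ by uniqueness, and its regularity persists up to $s_0$.
\end{proof}

\begin{remark}[Smooth data]\label{re:smooth}
If the Cauchy data are smooth, then so are the scattering data, by (4). For smooth scattering data, \cite{FG} and \cite[Theorem~1.1]{Hi} give a smooth vacuum metric $s^{-2}(-\dd s^2+H)$ near $\I^+$ whose asymptotic expansion is the full Fefferman--Graham series. By Proposition~\ref{prop:iso} it is isometric to $g$. This recovers the expansion to all orders from \cite{Le}, and smallness is now needed only in $H^k\times H^{k-1}$. Propositions~\ref{prop:back} and \ref{prop:iso} also show that every such smooth metric can be put into our gauge.
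\end{remark}

We finish with de Sitter space, where $(X,\sigma)$ is the round sphere. The equation $\Box s=(n-1)s$ for a function $s(t)$ reads
\[
\ddot s+n\tanh(t)\,\dot s+(n-1)s=0.
\]
By the Frobenius method it has a solution $s=2e^{-t}(1+O(e^{-t}))$, and this expansion may be differentiated. In this coordinate $Z=O(s)$. So $g_{\mathrm{dS}}$ is a smooth element of $\M^k(s_0)$ for small $s_0$, and its scattering data are $(g_{\mathbb S^n},0)$. Choose a smooth function $T(t)$ with $\dot T<0$ that equals $s(t)$ for large $t$ and $3-s(-t)$ for large $-t$. Define $f$ by $\Box_{g_{\mathrm{dS}}}T=f(T)$. On $(0,3)_T\times\mathbb S^n$ we impose the gauge in which $\Box_gT=f(T)$ and the projection to $\mathbb S^n$ is a wave map.

\begin{theorem}[Global scattering near de Sitter space]\label{thm:dS}
Let $n\geq3$ and $k>\frac n2+1$, and fix a slice $T=T_0$. The de Sitter data have neighborhoods in each of the following three spaces, between which evolution in the above gauge defines homeomorphisms:
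\begin{enumerate}
\item $\mathcal S^k\times\mathcal G^k$ at $\I^-$;
\item the space of vacuum data $(\gamma,K)\in H^k\times H^{k-1}$ at $T_0$, together with lapse and shift in $H^k$;
\item $\mathcal S^k\times\mathcal G^k$ at $\I^+$.
\end{enumerate}
The three distances from the de Sitter data are comparable, and the solutions are causally geodesically complete.
\end{theorem}

\begin{proof}
Near the two ends the gauge is $\Upsilon=0$, in the variables $T$ and $3-T$. There Theorems~\ref{thm:stab} and \ref{thm:main}(3) apply, with $g_*=g_{\mathrm{dS}}$. On the compact range of $T$ in between, it is a generalized wave gauge, and the classical theory applies in both directions of time. Composing the resulting maps proves the theorem.
\end{proof}

Theorem~\ref{thm:rough1} follows by giving the lapse and shift, or the gauge data, their de Sitter values.

\end{document}
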